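\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}

\newcommand{\partn}[1]{{\smallskip\noindent\textbf{#1.}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\overline{\C}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\chiinf}{\chi_{\inf}}
\newcommand{\chisup}{\chi_{\sup}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Randomized inducing for rational maps]{Randomized inducing and the \\ thermodynamics of rational maps}
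\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of a theorem of Przytycki and Rivera-Letelier on the potentials $-t\ln|f'|$ of a complex rational map~$f$: between the condensation point and the freezing point the pressure is real analytic, and there is a unique equilibrium state, which is mixing.
Their theorem assumes that~$f$ is expanding away from critical points and has arbitrarily small nice couples.
The proof given here uses neither assumption, so it applies to every rational map of degree at least two.
It also shows that the mixing is exponential.
The Markov inducing scheme is replaced by a randomized stopping rule, whose transfer operator acts on Lipschitz functions on the Julia set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the equilibrium states of a rational map~$f$ for the geometric potentials $-t\ln|f'|$, and the regularity in~$t$ of their pressure.
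Its aim is to give a simpler proof of the Main Theorem of Przytycki and Rivera-Letelier in~\cite{PR11}.

Negative values of~$t$ were treated for all rational maps by Makarov and Smirnov~\cite{MS00}, and the value $t=0$ in~\cite{FLM83,Lju83}.
For $t>0$ the potential is unbounded above near each critical point in the Julia set.
Generalized polynomial-like maps without recurrent critical points were studied in~\cite{MS03,SU03}.
Recurrent critical points were first allowed in~\cite{PR11}, under two hypotheses: $f$ is uniformly expanding on the orbits in the Julia set that avoid any given neighborhood of the critical points, and these points have arbitrarily small nested pairs of neighborhoods with a Markov property, called nice couples.
Both hypotheses turn out to be unnecessary.

From now on~$f$ is a rational map of degree $d\ge2$, with Julia set~$J$.

\subsection{The geometric pressure}
Denote by~$\sM$ the set of $f$-invariant Borel probability measures on~$J$.
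For $\mu\in\sM$ write~$h_\mu$ for its entropy and $\chi_\mu=\int\ln|f'|\,d\mu$ for its Lyapunov exponent.
The \emph{pressure function} is
$$ P(t)=\sup_{\mu\in\sM}(h_\mu-t\chi_\mu), $$
and a measure realizing the supremum is an \emph{equilibrium state} for $-t\ln|f'|$.
Let~$\chiinf$ and~$\chisup$ be the infimum and the supremum of~$\chi_\mu$ over~$\sM$.
The \emph{condensation point} and the \emph{freezing point}, which may be infinite, are
$$ t_-=\inf\{t \mid P(t)+t\chisup>0\}, \qquad t_+=\sup\{t \mid P(t)+t\chiinf>0\}. $$

\subsection{The thermodynamics of an arbitrary rational map}
\begin{maintheo}
For every rational map~$f$ of degree at least two, we have the following.
\begin{description}
\item[Analyticity of the pressure function]
$P$ is real analytic on $(t_-,t_+)$.
Moreover $P(t)=-t\chisup$ for $t\le t_-$, and $P(t)=-t\chiinf$ for $t\ge t_+$.
\item[Equilibrium states]
If $t_0\in(t_-,t_+)$, then $-t_0\ln|f'|$ has exactly one equilibrium state~$\mu$, and~$\mu$ is ergodic and mixing.
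In fact there are $C,a>0$ such that, for every Lipschitz function~$\phi$ and every bounded Borel function~$u$ on~$J$,
\begin{equation}\label{e:decay}
\left|\int\phi\cdot u\circ f^n\,d\mu-\int\phi\,d\mu\int u\,d\mu\right|\le Ce^{-an}\|\phi\|_{\Lip}\|u\|_\infty .
\end{equation}
\end{description}
\end{maintheo}

This contains the Main Theorem of~\cite{PR11} and the variant for pleasant couples proved there.
It also covers maps with Siegel discs, Herman rings or Cremer points, and all infinitely renormalizable polynomials.
We have not found the unconditional statement in the literature.
Analyticity near $t=0$ for a general map is left open in~\cite{PR11}, and the survey~\cite{Prz18} retains the hypotheses.
The existence of equilibrium states for all rational maps, before the first zero of~$P$, was anticipated by Dobbs~\cite{Dob12}.

\begin{rema}
By~\eqref{e:decay}, the conditional expectations of a Lipschitz function of mean zero, given~$f^n$, decay exponentially in~$L^1(\mu)$ and hence in~$L^2(\mu)$.
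So the Central Limit Theorem, with possibly zero variance, follows from~\cite{Gor69}.
\end{rema}

\subsection{Notes and references}
Analogous theorems for interval maps are in~\cite{PR19,DT23}; like~\cite{PR11}, they rest on Markov induced maps.
So does the treatment in~\cite{SUZ15} of H\"older potentials for arbitrary rational maps.
More recently, Huneycutt and Thompson~\cite{HT26} gave a simple proof of uniqueness by specification, for parabolic maps without critical points in~$J$.
Delplanque and Li~\cite{DL26} use symbolic dynamics to prove exponential mixing of measures of maximal entropy for smooth maps with critical points.

Several ideas below are borrowed.
The count of bad pre-images (Lemma~\ref{l:count}) adapts \cite[Lemma~7.1]{PR07} and \cite[\S3.3]{PR11}.
Playing this count against the gap between~$P(t)$ and the weight of a single orbit is the guiding idea of~\cite{PR11}.
Lemma~\ref{l:derivative} is a version of estimates in~\cite{PRS03} and \cite[\S2.3]{PR11}.
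Smooth cutoffs in place of a Markov partition were used by Baladi and Smania~\cite{BS12} in towers for unimodal maps.
Operator renewal equations come from Sarig~\cite{Sar02} and Gou\"ezel~\cite{Gou04}.
Finding~$P$ by the implicit function theorem follows~\cite{SU03,PR11}, and deducing uniqueness from differentiability is classical~\cite[\S9.5]{Wal82}.
What we add is the stopping rule of~\S\ref{s:inducing} and its use.

\subsection{Strategy and organization}
In~\cite{PR11} an orbit is stopped when it returns, with a univalent pull-back, to a nice neighborhood of the critical points.
This gives a Markov map.
However, each bad pull-back then carries infinitely many branches, and their total weight has to be estimated.
That is the hardest step of~\cite{PR11}.
It is done with a Whitney decomposition, and it uses the expansion away from critical points.

We stop an orbit as soon as a ball of fixed radius pulls back univalently along it, \emph{wherever the orbit happens to be}.
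Then only~$O(e^{\eps n})$ pre-images of a given point are stopped at time~$n$, and the derivative at each of them is controlled by~$\chiinf$ and~$\chisup$.
Multiplying these two bounds gives the exponential tail.
This rule is not Markov, and a sharp threshold would make its transfer operator discontinuous.
So we stop with a probability that depends in a Lipschitz way on the radius of univalence.
The transfer operator~$R$ then acts on~$\Lip(J)$, where it has a spectral gap, and all assertions are read off from its leading eigenvalue and eigenfunction.

The background we quote is listed in~\S\ref{s:preliminaries}.
We use no result of~\cite{PR11}, nor the theory of countable Markov systems, Young towers, or the uniqueness theorem of~\cite{Dob12}.
The two bounds just mentioned are proved in~\S\ref{s:pull-backs}, the operator~$R$ is constructed in~\S\ref{s:inducing}, and the Main Theorem is deduced in~\S\ref{s:proof}.

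\section{Preliminaries}\label{s:preliminaries}
Here we set up notation, prove the elementary part of the Main Theorem, and state the results we quote.

\subsection{Notation and terminology}
We use the spherical metric throughout.
The set of critical points of~$f$ is~$\Crit$, the space of complex Lipschitz functions on~$J$ is~$\Lip(J)$, and~$\spr$ stands for spectral radius.
The letter~$C$ denotes constants that may change from line to line.

The map~$f$ has infinitely many repelling cycles, and it is topologically exact on~$J$~\cite[\S14]{Mil06}.
Thus for each $\rho>0$ there is~$M(\rho)$ such that
\begin{equation}\label{e:exact}
f^n(J\cap B(x,\rho))=J \quad\text{for all } x\in J \text{ and } n\ge M(\rho).
\end{equation}

An \emph{inverse branch of order~$n$} on a ball~$B$ is a holomorphic map $g\colon B\to\CC$ such that $f^n\circ g$ is the identity.
Its image is a connected component of~$f^{-n}(B)$, so distinct branches of order~$n$ have disjoint images.
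Fix three cycles, and fix $\rho_0>0$ so small that a ball of radius~$\rho_0$ is convex, does not contain~$J$, and meets at most one of these cycles.
An inverse branch~$g$ on a ball $B(x,\rho)$ with $\rho\le\rho_0$ omits two of the cycles.
So Koebe's theorem gives a constant~$K$, depending only on~$f$, such that
\begin{equation}\label{e:Koebe}
\ln|g'| \text{ is } (K/\rho)\text{-Lipschitz on } B(x,\rho/2).
\end{equation}
In particular $e^{-K}\le|g'|/|g'(x)|\le e^K$ on that ball.

\subsection{Elementary properties of the pressure}\label{ss:elementary}
Each $\mu\in\sM$ has $\chi_\mu\ge0$ by~\cite{Prz93}, so $\ln|f'|$ is $\mu$-integrable.
Ruelle's inequality gives $h_\mu\le2\chi_\mu$.
Also $P(0)=\ln d$ by~\cite{Lju83}.
Hence~$P$ is finite and convex, and so continuous.
Put
$$ \kappa(t)=\sup_{\mu\in\sM}(-t\chi_\mu)=\max\{-t\chiinf,-t\chisup\}\le P(t). $$
The function $P(t)+t\chiinf=\sup_\mu(h_\mu-t(\chi_\mu-\chiinf))$ is continuous, non-negative and non-increasing.
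So it is positive for $t<t_+$ and zero for $t\ge t_+$.
Likewise $P(t)+t\chisup$ is positive for $t>t_-$ and zero for $t\le t_-$.
This proves the formulas for~$P$ outside $(t_-,t_+)$, and shows that
$$ t\in(t_-,t_+) \iff P(t)>\kappa(t). $$

\subsection{Three quoted results}
\begin{fact}[Conformal measures]\label{f:conformal}
For $t\in(t_-,t_+)$ there is a probability measure~$m$ with support~$J$ such that
$$ m(f(A))=e^{P(t)}\int_A|f'|^t\,dm $$
whenever~$f$ is injective on the Borel set $A\subset J\setminus\Crit$.
\end{fact}
For $t>0$ this is in \cite[Theorem~A]{PRS04}, and for $t=0$ one takes the measure of maximal entropy.
For $t<0$ see \cite[\S3.5]{MS00} and \cite[Theorem~A.7]{PRS04}; there~$m$ is an eigenmeasure of the transfer operator, and $m(\Crit)=0$.
In this last case full support is sometimes stated only for non-exceptional maps, so we check it.
If~$m$ vanished on a non-empty open subset of~$J$, then by~\eqref{e:exact} it would be carried by the critical values of an iterate of~$f$.
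The image of an atom is an atom, so there would be a cycle of atoms.
Its exponent~$\chi$ would satisfy $P(t)=-t\chi\le\kappa(t)$, which is false.

\begin{fact}[Katok's approximation; {\cite[Theorem~11.6.1 and \S4.4]{PU10}}]\label{f:Katok}
Let $\mu\in\sM$ be ergodic with $\chi_\mu>0$.
Let $\varphi=-t\ln|f'|+\psi$, with $t\in\R$ and~$\psi$ real and Lipschitz, and let $b<h_\mu+\int\varphi\,d\mu$.
Then there is a transitive expanding repeller $X\subset J$ on which the topological pressure of~$\varphi$ exceeds~$b$.
For each $x\in X$ this pressure equals
$$ \lim_{n\to\infty}\frac1n\ln\sum_{y\in X\cap f^{-n}(x)}\exp\sum_{j=0}^{n-1}\varphi(f^j(y)). $$
\end{fact}

\begin{fact}[Hennion~\cite{Hen93}]\label{f:Hennion}
Let~$T$ be a bounded operator on~$\Lip(J)$.
Suppose that, for a norm~$\|\cdot\|$ equivalent to the Lipschitz norm, we have $\|T^k\phi\|\le A_k\|\phi\|+C_k\|\phi\|_\infty$ for all~$k$ and~$\phi$.
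Then the essential spectral radius of~$T$ is at most $\liminf_k A_k^{1/k}$.
That is, each spectral value of larger modulus is an isolated eigenvalue of finite algebraic multiplicity.
\end{fact}

We also use the analytic perturbation theory of a simple isolated eigenvalue~\cite[\S VII.1]{Kat95}.

\section{Univalent pull-backs and bad pre-images}\label{s:pull-backs}
In this section we estimate the derivative along an orbit that has a large univalent pull-back, and count the orbits that have none.

\subsection{The radius of univalence}
For $y\in\CC$ and $n\ge0$, let~$r_n(y)$ be the largest $\rho\le\rho_0$ such that some inverse branch of order~$n$ on $B(f^n(y),\rho)$ sends~$f^n(y)$ to~$y$.
If~$y$ is a critical point of~$f^n$, put $r_n(y)=0$.
Composing the branch with~$f^j$ shows that
\begin{equation}\label{e:monotone}
r_{n-j}(f^j(y))\ge r_n(y) \quad\text{for } 0\le j\le n.
\end{equation}
Moreover, for each path~$\gamma$ from~$y$ to~$y'$,
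\begin{equation}\label{e:length}
|r_n(y)-r_n(y')|\le\operatorname{length}(f^n\circ\gamma).
\end{equation}
Indeed, suppose this length~$l$ is less than~$r_n(y)$, and let~$g$ be the branch through~$y$ on $B=B(f^n(y),r_n(y))$.
Then $f^n\circ\gamma$ stays in~$B$, so~$\gamma$ stays in the component~$g(B)$ of~$f^{-n}(B)$.
Hence $r_n(y')\ge r_n(y)-l$, and~\eqref{e:length} follows by symmetry.

Note also that~$r_n$ is bounded below, uniformly in~$n$, on each expanding repeller and in particular on each repelling cycle.

\begin{lemm}\label{l:derivative}
Let $\rho\in(0,\rho_0]$, and consider the pairs $(y,n)$ with $y\in J$ and $r_n(y)\ge\rho$.
\begin{enumerate}
\item[1.]
For each $\eps>0$ there is $C>0$ such that for all these pairs
$$ C^{-1}e^{n\chiinf}\le|(f^n)'(y)|\le Ce^{n(\chisup+\eps)}. $$
\item[2.]
$|(f^n)'(y)|\to\infty$ as $n\to\infty$, uniformly in~$y$.
\end{enumerate}
\end{lemm}
\begin{proof}
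Let $x=f^n(y)$, and let~$g$ be the branch through~$y$ on $B(x,\rho)$.

\partn{1}
If the upper bound failed, there would be arbitrarily long orbit segments in~$J$ on which $\ln|f'|$ has average at least $\chisup+\eps$.
Since $\ln|f'|$ is upper semi-continuous, a limit of their empirical measures would be an element of~$\sM$ with exponent at least $\chisup+\eps$.
This is impossible.

For the lower bound put $M=M(\rho/2)$, $F=f^{n+M}$ and $A=g(J\cap\overline{B(x,\rho/2)})$.
By~\eqref{e:exact} we have $F(A)=J\supset A$.
So the compact set $\bigcap_{k\ge0}F^{-k}(A)$ is non-empty, and it carries an $F$-invariant probability measure~$\nu$.
The average of $\nu,f_*\nu,\ldots,f_*^{n+M-1}\nu$ belongs to~$\sM$.
Hence, by~\eqref{e:Koebe},
$$ n\chiinf\le(n+M)\chiinf\le\int\ln|F'|\,d\nu\le\ln|(f^n)'(y)|+K+M\ln\sup|f'|. $$

\partn{2}
Suppose $|(f^n)'(y)|\le T$.
By~\eqref{e:Koebe} the set $g(B(x,\rho/2))$ contains $B(y,\rho')$, where $\rho'=e^{-K}\rho/(2T)$.
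So $f^n(B(y,\rho'))$ lies in $B(x,\rho/2)$ and does not contain~$J$.
Therefore $n<M(\rho')$.
\end{proof}

\subsection{Bad pre-images}
\begin{lemm}\label{l:count}
For each $\eps>0$ there are $\delta_0\in(0,\rho_0]$ and $C>0$ such that, for all $x\in J$ and all $n,N\ge0$,
$$ \#\{y\in f^{-n}(x) \mid r_j(y)<\delta_0 \text{ whenever } N<j\le n\}\le Cd^Ne^{\eps n}. $$
\end{lemm}
\begin{proof}
Put $D=d(2d-2)$.
Choose $\alpha\in(0,1)$ with $1+D\alpha\le e^{\eps/2}$, and then an integer~$L \ge 1$ with $\alpha^{-(2d-1)/L}\le e^{\eps/2}$.
No critical point in~$J$ is periodic.
So there is $\eta>0$ such that, for each $c\in\Crit$, any two visits of an orbit in~$J$ to $B(c,\eta)$ are more than~$L$ iterates apart.
Choose~$\delta_0$ so that the pull-backs of balls of radius~$\delta_0$ by $f,\ldots,f^L$ have diameter less than~$\eta$.

Let~$y$ be in the set to be counted, and write $y_j=f^j(y)$.
We define times $n=n_0>n_1>\cdots>n_k\ge0$, stopping as soon as $n_k\le N$.
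If $n_i>N$, then $r_{n_i}(y)<\delta_0$.
So when $B(y_{n_i},\delta_0)$ is pulled back along the orbit of~$y$, some component contains a critical point.
Let~$W$ be the first such component, $c_{i+1}$ a critical point in it, and~$n_{i+1}$ the corresponding time, so that $y_{n_{i+1}}\in W$.

The set~$W$ is determined by $y_{n_i}$, $n_i-n_{i+1}$ and~$c_{i+1}$.
The map $f^{n_i-n_{i+1}}$ has degree at most~$d$ on~$W$, because the preceding pull-backs are univalent.
So, once the times are given, $y_{n_i}$ leaves at most~$D$ choices for~$y_{n_{i+1}}$.
Finally~$y_{n_k}$ leaves at most~$d^N$ choices for~$y$.

At most~$n/L$ indices~$i$ have $n_i-n_{i+1}>L$.
For every other index we have $y_{n_{i+1}}\in B(c_{i+1},\eta)$, and this happens at most $n/L+1$ times for each critical point.
Thus $k\le k_*:=(2d-1)(n/L+1)$, and the number of points~$y$ is at most
\[ d^N\sum_{k\le k_*}\binom nkD^k\le d^N\alpha^{-k_*}(1+D\alpha)^n\le d^N\alpha^{-(2d-1)}e^{\eps n}. \qedhere \]
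\end{proof}

\section{A randomized inducing scheme}\label{s:inducing}
We now define the stopping rule and its transfer operator, and relate this operator to the pressure.
For the rest of the paper fix $t_0\in(t_-,t_+)$, and $\eps>0$ such that $P(t_0)>\kappa(t_0)+3\eps$.

\subsection{The stopping rule}
Fix a repelling cycle~$O$, of period~$q$, that is disjoint from the forward orbits of the critical points.
It exists because each of these orbits meets at most one cycle.
Let~$\delta_0$ be given by Lemma~\ref{l:count}, and choose $\delta\in(0,\delta_0/3]$ such that $r_n\ge6\delta$ on~$O$ for all~$n$.
By Lemma~\ref{l:derivative} and~\eqref{e:Koebe} there is a positive multiple~$N$ of~$q$ such that each inverse branch~$g$ of order at least~$N$ on a ball $B(x,\delta)$, with $x\in J$, satisfies
\begin{equation}\label{e:contraction}
|g'|\le\tfrac12 \quad\text{on } B(x,\delta/2).
\end{equation}

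Let~$\Theta$ be the continuous function equal to~$0$ on $[0,2\delta]$, to~$1$ on $[3\delta,\infty)$, and affine in between.
Define functions on~$J$ by
$$ \theta_n=0 \ \text{ for } n<N, \qquad \theta_N=\tfrac12\,\Theta\circ r_N, \qquad \theta_n=\Theta\circ r_n \ \text{ for } n>N, $$
$$ v_0=1, \qquad v_n=\prod_{j=1}^n(1-\theta_j), \qquad w_n=\theta_nv_{n-1}=v_{n-1}-v_n. $$
Think of the orbit of~$y$ as being stopped at time~$n$ with probability~$\theta_n(y)$, if it was not stopped before.
Then~$w_n$ is the probability of stopping exactly at time~$n$, and~$v_n$ is that of going on.
The factor~$\frac12$ in~$\theta_N$ serves only to rule out periodicity.
We need four properties.
\begin{enumerate}
\item[(a)]
If $w_n(y)>0$, then $n\ge N$ and $r_n(y)>2\delta$.
\item[(b)]
Each $x\in J$ has at most $Ce^{\eps n}$ pre-images~$y$ under~$f^n$ with $v_n(y)>0$ or $w_n(y)>0$.
\item[(c)]
On~$O$ we have $w_N=w_{N+1}=\frac12$.
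\item[(d)]
If some iterate of~$y$ lies in~$O$, then $w_n(y)>0$ for some~$n$.
\end{enumerate}
Properties~(a) and~(c) are immediate.
For $n\ge1$, a point~$y$ as in~(b) has $v_{n-1}(y)>0$, so $r_j(y)<3\delta$ for $N<j\le n-1$.
Now apply Lemma~\ref{l:count} to each of the at most~$d$ points of~$f^{-1}(x)$.
To prove~(d), let $f^k(y)\in O$.
Then $r_k(y)>0$ by the choice of~$O$.
For large~$n$, the pull-back of $B(f^n(y),3\delta)$ along~$O$ to~$f^k(y)$ is univalent and lies in $B(f^k(y),r_k(y))$.
So $r_n(y)\ge3\delta$, and $w_1(y)+\cdots+w_n(y)=1-v_n(y)=1$.

\subsection{The transfer operator}
Fix a Lipschitz function $\psi\colon J\to[-1,1]$; it will be used only to prove uniqueness.
Let~$\Omega$ be the open set of those $\zeta=(t,p,s)\in\C^3$ such that
$$ |t-t_0|<1, \qquad |s|<1, \qquad \re p>\kappa(\re t)+|s|+3\eps. $$
It contains $\zeta_0=(t_0,P(t_0),0)$.
For $\zeta\in\Omega$, and for $y\in J$ not critical for~$f^n$, put
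$$ \omega_n(y)=e^{-pn}\,|(f^n)'(y)|^{-t}\exp\Bigl(s\sum_{j=0}^{n-1}\psi(f^j(y))\Bigr). $$
By Lemma~\ref{l:derivative}, for each $\rho>0$ there is~$C(\rho)$, independent of~$\zeta$, such that
\begin{equation}\label{e:weight}
|\omega_n(y)|\le C(\rho)e^{-2\eps n} \quad\text{whenever } r_n(y)\ge\rho.
\end{equation}
For a bounded function~$\phi$ on~$J$ define
$$ R_n\phi(x)=\sum_{y\in f^{-n}(x),\ w_n(y)>0}w_n(y)\,\omega_n(y)\,\phi(y), $$
and put $R(z)=\sum_{n\ge1}z^nR_n$ and $R=R(1)$.
We write~$R^\zeta$ when the parameter needs to be shown.
For real~$\zeta$ the operators~$R_n$ are positive.

On~$\Lip(J)$ we use the equivalent norm $\|\phi\|=\|\phi\|_\infty+\|\lip\phi\|_\infty$, where
$$ \lip\phi(x)=\sup\left\{\frac{|\phi(x)-\phi(x')|}{\dist(x,x')} \;\middle|\; x'\in J,\ 0<\dist(x,x')<\delta/2\right\}. $$

\begin{prop}[Key estimates]\label{p:key}
\
\begin{enumerate}
\item[1.]
There is $C>0$ such that for all $\zeta\in\Omega$, all $0\le k\le n$ and all $\phi,\xi\in\Lip(J)$,
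$$ \|R_n(\phi\cdot\xi\circ f^k)\|\le Cne^{-\eps n}\|\phi\|\,\|\xi\|. $$
In particular~$R(z)$ is a bounded operator on~$\Lip(J)$ for $|z|<e^\eps$, and it depends holomorphically on $(\zeta,z)$.
\item[2.]
If $\zeta\in\Omega$ is real and $|z|\le1$, then the essential spectral radius of~$R(z)$ is at most $\frac12\spr R$.
\end{enumerate}
\end{prop}
\begin{proof}
\

\partn{1}
By~(a) we may assume $n\ge N$.
Put $T\phi=R_n(\phi\cdot\xi\circ f^k)$, and let $x,x'\in J$ satisfy $\dist(x,x')<\delta/2$.
By~(a), each pre-image that contributes to $T\phi(x)$ or to $T\phi(x')$ lies on an inverse branch~$g$ of order~$n$ defined on $B(x,\delta)$.
By~(b), at most $Ce^{\eps n}$ such branches contribute.
Summing over them, at both~$x$ and~$x'$ we have
$$ T\phi=\sum_gA_g\cdot\phi\circ g, \qquad\text{where } A_g=(w_n\cdot\omega_n\cdot\xi\circ f^k)\circ g. $$

For $0\le j\le n$ the map $f^j\circ g$ is an inverse branch on $B(x,\delta)$.
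So its derivative is bounded by a constant on $B(x,\delta/2)$, by Lemma~\ref{l:derivative} and~\eqref{e:Koebe}.
Together with~\eqref{e:length} and~\eqref{e:Koebe}, this shows that
$$ \theta_j\circ g, \qquad \psi\circ f^j\circ g, \qquad \ln|g'| $$
are $C$-Lipschitz on $J\cap B(x,\delta/2)$.
Likewise $\xi\circ f^k\circ g$ is $C\|\xi\|$-Lipschitz there.
Hence $w_n\circ g$ and the exponent of $\omega_n\circ g$ are $Cn$-Lipschitz.
Since $r_n\circ g\ge\delta/2$ on this set, \eqref{e:weight} shows that~$A_g$ is bounded by $Ce^{-2\eps n}\|\xi\|$ and has Lipschitz constant at most $Cne^{-2\eps n}\|\xi\|$.
Using~\eqref{e:contraction} we obtain
\begin{equation}\label{e:difference}
\frac{|T\phi(x)-T\phi(x')|}{\dist(x,x')}\le\frac12\sum_g|A_g(x)|\,\lip\phi(g(x))+Cne^{-\eps n}\|\xi\|\,\|\phi\|_\infty.
\end{equation}
As $\sum_g|A_g(x)|\le Ce^{-\eps n}\|\xi\|$, the estimate in part~1 follows.

Taking $\xi=1$, we see that~$R(z)$ is locally bounded in $(\zeta,z)$.
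Each value $R(z)\phi(x)$ is holomorphic in $(\zeta,z)$, so Cauchy's estimates give holomorphy in operator norm.

\partn{2}
Take $\xi=1$ in~\eqref{e:difference} and sum over~$n$.
This gives the pointwise inequality
$$ \lip(R(z)\phi)\le\tfrac12R(\lip\phi)+C\|\phi\|_\infty. $$
Since~$R$ is positive, iteration yields
$$ \|R(z)^k\phi\|\le2^{-k}\|R^k1\|_\infty\|\phi\|+C_k\|\phi\|_\infty, $$
and Fact~\ref{f:Hennion} applies.
\end{proof}

\subsection{The renewal equation}
Put $U_0=I$ and $U_n=\sum_{j=1}^nU_{n-j}R_j$.
Thus $\sum_nz^nU_n=(I-R(z))^{-1}$ for small~$|z|$.

\begin{lemm}\label{l:renewal}
Let $\zeta=(t,p,s)\in\Omega$ be real, and suppose that $\spr R<1$.
Then $h_\mu-t\chi_\mu+s\int\psi\,d\mu\le p$ for every $\mu\in\sM$.
\end{lemm}
\begin{proof}
By the ergodic decomposition we may assume that~$\mu$ is ergodic.
If $\chi_\mu=0$, then $h_\mu=0$, and the left side is at most $\kappa(t)+|s|<p$.
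Suppose $\chi_\mu>0$.
For $\rho\in(0,\rho_0]$ put
$$ Z_n\phi(x)=\sum_{y\in f^{-n}(x),\ r_n(y)\ge\rho}\omega_n(y)\phi(y), \qquad B_n\phi=Z_n(v_n\phi). $$
Each expanding repeller lies in $\bigcap_n\{r_n\ge\rho\}$ for some~$\rho$.
So by Fact~\ref{f:Katok} it suffices to show, for each~$\rho$, that $\|Z_n1\|_\infty$ is bounded in~$n$.

From $1=v_n+\sum_{j=1}^nw_j$ and~\eqref{e:monotone} we get, for $\phi\ge0$,
$$ Z_n\phi\le B_n\phi+\sum_{j=1}^nZ_{n-j}R_j\phi. $$
By induction $Z_n\phi\le\sum_{k=0}^nB_kU_{n-k}\phi$.
Now $U_i1\le\sum_{j\ge0}R^j1$, which is bounded because $\spr R<1$.
Moreover $\|B_k1\|_\infty\le Ce^{-\eps k}$, by~(b) and~\eqref{e:weight}.
Summing over~$k$ completes the proof.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}
We first describe the spectrum of~$R$ when $p=P(t)$.
We then derive analyticity and uniqueness, existence, and mixing, in this order.

\subsection{The spectral gap}
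Let~$t$ be real with $\zeta=(t,P(t),0)\in\Omega$, and let~$m$ be the measure of Fact~\ref{f:conformal}.
The function~$w_n$ vanishes at the critical points of~$f^n$.
So a change of variables gives, for bounded Borel functions~$\phi$ and~$u$,
\begin{equation}\label{e:duality}
\int R_n\phi\cdot u\,dm=\int w_n\,\phi\cdot u\circ f^n\,dm.
\end{equation}
Since $\sum_nw_n\le1$, it follows that
\begin{equation}\label{e:L1}
\int R|\phi|\,dm\le\int|\phi|\,dm.
\end{equation}

\begin{prop}\label{p:gap}
For such a parameter~$\zeta$, the following properties hold.
\begin{enumerate}
\item[1.]
The number~$1$ is an algebraically simple eigenvalue of~$R$, with an eigenfunction $\phi_0\ge0$.
The rest of the spectrum lies in a disc centered at~$0$ of radius less than~$1$.
\item[2.]
The operator $I-R(z)$ is invertible when $|z|\le1$ and $z\ne1$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $x_0\in O$, and suppose that
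$$ R(z)\phi=\lambda\phi, \qquad |z|\le1\le|\lambda|, \qquad \phi\in\Lip(J)\setminus\{0\}. $$
In steps~1 and~2 we show that $R|\phi|=|\phi|$, that $\phi(x_0)\ne0$, and that $z=\lambda=1$.

\partn{1}
We have $|\lambda\phi|\le|z|\,R|\phi|$.
Integrating and using~\eqref{e:L1} gives $|\lambda|=|z|=1$.
Since~$m$ has full support, it also gives $R|\phi|=|\phi|$ everywhere.
So there is equality in the triangle inequality for the series defining $R(z)\phi$.
Put $G=\{\phi\ne0\}$, and $\sigma=\phi/|\phi|$ on~$G$.
Then
\begin{equation}\label{e:phase}
y\in G,\ w_n(y)>0 \quad\Longrightarrow\quad f^n(y)\in G,\ \ \lambda\sigma(f^n(y))=z^n\sigma(y).
\end{equation}

\partn{2}
By~\eqref{e:exact}, the open set~$G$ contains an iterated pre-image of~$x_0$.
Repeated use of~(d) and~\eqref{e:phase} leads from it to a point of $G\cap O$.
Recall that~$f^N$ is the identity on~$O$.
So~(c) and~\eqref{e:phase} show that $O\subset G$, that $\lambda=z^N$, and that $\sigma\circ f=z\sigma$ on~$O$.
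Thus $z^q=1$, and hence $\lambda=1$.

If $y\in G\cap f^{-k}(x_0)$, then~(d) and~\eqref{e:phase} give $n\ge k$ such that
$$ z^n\sigma(y)=\sigma(f^n(y))=z^{n-k}\sigma(x_0). $$
So $\sigma(x_0)=z^k\sigma(y)$.
By~\eqref{e:exact} there are points $y_k\in f^{-k}(x_0)$ converging to~$x_0$.
Since~$\sigma$ is continuous at~$x_0$, we get $z^k\to1$ as $k\to\infty$.
Therefore $z=1$.

\partn{3}
We have $\spr R\ge1$.
Otherwise, by upper semi-continuity of the spectral radius, Lemma~\ref{l:renewal} would apply to $(t,p,0)$ for some $p<P(t)$, contrary to the definition of~$P(t)$.

By Proposition~\ref{p:key}, the spectral values of~$R$ of maximal modulus are isolated eigenvalues of finite multiplicity.
By steps~1 and~2 the only one is~$1$.
Its eigenspace contains a non-negative function $\phi_0 \neq 0$, and it has dimension one because evaluation at~$x_0$ is injective on it.
There is no Jordan block, since $R\phi=\phi+\phi_0$ would give $R^k\phi=\phi+k\phi_0$, contradicting~\eqref{e:L1}.
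This proves part~1.

For $|z|\le1$ the essential spectral radius of~$R(z)$ is now at most~$\frac12$.
So if $I-R(z)$ is not invertible, then~$1$ is an eigenvalue of~$R(z)$, and $z=1$ by step~2.
\end{proof}

\subsection{Analyticity and uniqueness}\label{ss:analyticity}
Apply Proposition~\ref{p:gap} at~$\zeta_0$.
For~$\zeta$ near~$\zeta_0$ the operator~$R^\zeta$ has a simple eigenvalue~$\lambda(\zeta)$, holomorphic in~$\zeta$, with $\lambda(\zeta_0)=1$.
The rest of its spectrum lies in a fixed disc centered at~$0$ of radius less than~$1$.
For real~$\zeta$ the spectrum is symmetric under conjugation, so~$\lambda(\zeta)$ is real and equal to $\spr R^\zeta$.

At~$\zeta_0$ we have $R^k\phi\to\ell(\phi)\phi_0$, where~$\ell$ is a positive functional with $\ell(\phi_0)=1$.
Hence
\begin{equation}\label{e:transversal}
\frac{\partial\lambda}{\partial p}(\zeta_0)=-\ell\Bigl(\sum_nnR_n\phi_0\Bigr)\le-\ell(R\phi_0)=-1.
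\end{equation}
The implicit function theorem provides a real analytic function $\pi(t,s)$ with the following property.
For real $\zeta=(t,p,s)$ near~$\zeta_0$, the number $\spr R^\zeta-1$ has the sign of $\pi(t,s)-p$.

Since~$P$ is continuous, Proposition~\ref{p:gap} gives $P(t)=\pi(t,0)$ for~$t$ near~$t_0$.
So~$P$ is real analytic near~$t_0$.

Now let~$\mu$ be any equilibrium state for $-t_0\ln|f'|$.
Apply Lemma~\ref{l:renewal} and let~$p$ decrease to $\pi(t_0,s)$.
For small real~$s$ we get
$$ P(t_0)+s\int\psi\,d\mu\le\pi(t_0,s), $$
with equality at $s=0$.
So $\int\psi\,d\mu=\partial_s\pi(t_0,0)$, a number that does not depend on~$\mu$.
As~$\psi$ is an arbitrary Lipschitz function with values in $[-1,1]$, there is at most one equilibrium state.

\subsection{Existence}
From here on $\zeta=\zeta_0$.
Put $G=\{\phi_0>0\}$ and $\nu=\phi_0m$.
By~\eqref{e:duality}, the equation $R\phi_0=\phi_0$ says that
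\begin{equation}\label{e:stationary}
\sum_{n\ge1}f^n_*(w_n\nu)=\nu.
\end{equation}
Comparing total masses gives $\sum_nw_n=1$ at $m$-almost every point of~$G$.
At such points $v_k=\sum_{n>k}w_n$.
So by~\eqref{e:duality} and Proposition~\ref{p:key},
\begin{equation}\label{e:tail}
\int_Gv_k\,dm\le\sum_{n>k}\int R_n1\,dm\le C(k+1)e^{-\eps k}.
\end{equation}
Therefore the measure
$$ \mu=\sum_{k\ge0}f^k_*(v_k\nu) $$
is finite, and we scale~$\phi_0$ to make it a probability.
It is invariant, because $v_{k-1}=v_k+w_k$ and~\eqref{e:stationary} give
$$ f_*\mu=\sum_{k\ge1}f^k_*(v_k\nu)+\sum_{k\ge1}f^k_*(w_k\nu)=(\mu-\nu)+\nu. $$

The measure $v_k\nu=\sum_{n>k}w_n\nu$ gives no mass to the critical points of~$f^{k+1}$.
So $\mu(\Crit)=0$, and~$\mu$ has a density~$\varrho$ with respect to~$m$.
By conformality and invariance, the conditional $\mu$-probability of~$y$ given~$f(y)$ is
$$ Q(y)=e^{-P(t_0)}|f'(y)|^{-t_0}\,\varrho(y)/\varrho(f(y)). $$
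Let~$\mathscr B$ be the Borel $\sigma$-algebra of~$J$, and~$\mathscr A$ a finite Borel partition of~$J$ into sets on which~$f$ is injective.
Then we have Rokhlin's inequality,
$$ h_\mu\ge H_\mu\Bigl(\mathscr A\Bigm|\bigvee_{k\ge1}f^{-k}\mathscr A\Bigr)\ge H_\mu(\mathscr A\mid f^{-1}\mathscr B)=-\int\ln Q\,d\mu. $$
Since $Q\le1$, this shows that $\ln Q$ is integrable.
So is $\ln|f'|$, and hence so is $\ln\varrho\circ f-\ln\varrho$.
This last function has integral zero: truncate $\ln\varrho$ at~$\pm T$, and let $T\to\infty$ using dominated convergence.
We conclude that $h_\mu\ge P(t_0)+t_0\chi_\mu$.
Thus~$\mu$ is an equilibrium state.

\subsection{Mixing}
It remains to prove~\eqref{e:decay}, which implies mixing and ergodicity because Lipschitz functions are dense in~$L^2(\mu)$.
Let $\|\phi\|\le1$ and $\|u\|_\infty\le1$, and put
$$ c_n=\int\phi\cdot u\circ f^n\,d\mu, \qquad I_n(\xi)=\int\xi\cdot u\circ f^n\,dm, \qquad \Lambda_n(\xi)=\int_Gv_n\,\xi\cdot u\circ f^n\,dm. $$

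\partn{1}
If~$\xi$ vanishes outside~$G$, then so does each~$R_j\xi$, by~\eqref{e:phase} applied to~$\phi_0$.
For such~$\xi$, the identity $1=v_n+\sum_{j=1}^nw_j$ and~\eqref{e:duality} give $I_n(\xi)=\Lambda_n(\xi)+\sum_{j=1}^nI_{n-j}(R_j\xi)$.
By induction,
$$ I_n(\xi)=\sum_{k=0}^n\Lambda_k(U_{n-k}\xi). $$
Next, insert $v_k=v_{k+n}+\sum_{j=1}^nw_{k+j}$ in the definition of~$\mu$.
By~\eqref{e:duality} we get $c_n=e_n+\sum_{j=1}^nI_{n-j}(\xi_j)$, where
$$ e_n=\sum_{k\ge0}\Lambda_{k+n}(\phi_0\cdot\phi\circ f^k), \qquad \xi_j=\sum_{k\ge0}R_{k+j}(\phi_0\cdot\phi\circ f^k). $$
By~\eqref{e:tail} and Proposition~\ref{p:key}, each of $|e_n|$, $\|\Lambda_n\|$ and $\|\xi_n\|$ is at most $C(n+1)e^{-\eps n}$.
So the generating functions $e(z)$, $\Lambda(z)$ and $\xi(z)$ of these three sequences are holomorphic for $|z|<e^\eps$.
For small~$|z|$ we have shown that
\begin{equation}\label{e:generating}
\sum_{n\ge0}c_nz^n=e(z)+\Lambda(z)(I-R(z))^{-1}\xi(z).
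\end{equation}

\partn{2}
Near $z=1$, the operator~$R(z)$ equals~$R^\zeta$ with $\zeta=(t_0,P(t_0)-\ln z,0)$.
So by~\eqref{e:transversal}, the function $(I-R(z))^{-1}$ has a simple pole at $z=1$, whose residue has range~$\C\phi_0$.
By Proposition~\ref{p:gap} there is $a\in(0,\eps)$ such that it has no other singularity in $|z|\le e^a$.

Since $\Lambda(1)\phi_0=\int u\,d\mu$, on this disc the right side of~\eqref{e:generating} is the sum of $b(\phi)\int u\,d\mu\,/(1-z)$ and a holomorphic function.
Here~$b(\phi)$ does not depend on~$u$, and the holomorphic function is bounded independently of~$\phi$ and~$u$.
Cauchy's estimates give
$$ \Bigl|c_n-b(\phi)\int u\,d\mu\Bigr|\le Ce^{-an}. $$
Taking $u=1$ shows that $b(\phi)=\int\phi\,d\mu$.
This proves~\eqref{e:decay}, and with it the Main Theorem. \qed

\end{document}
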